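\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\def\p{\partial}
\def\al{\alpha}
\def\bt{\beta}
\def\ga{\gamma}
\def\ep{\epsilon}
\def\ls{\lesssim}
\def\R{\mathbb{R}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}
\def\cX{\mathcal{X}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{The sharp decay threshold for quasilinear wave-Klein-Gordon systems in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}\ \ We study strongly coupled quasilinear wave-Klein-Gordon systems in $\R^{1+2}$ with quadratic null nonlinearities, for which Q.~Zhang obtained global solutions from small compactly supported data. We prove global existence and linear scattering for data that are small in a high order Sobolev space with weight $\jb{x}^a$, for any $a>1/2$. The exponent $1/2$ is sharp: for one of these systems and every $a<1/2$, there are arbitrarily small smooth data whose solutions break down in finite time.

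\section{Introduction}

This paper concerns the Cauchy problem in $\R^{1+2}$
\begin{equation}\label{sys}
\left\{\begin{aligned}
-\Box u&=F^u:=N_1(v,v)+N_2(u,v),\\
-\Box v+v&=F^v:=N_1(v,u)+N_2(u,u),
\end{aligned}\right.\qquad
(u,\p_tu,v,\p_tv)|_{t=0}=(u_0,u_1,v_0,v_1),
\end{equation}
where $\Box=-\p_t^2+\Delta$ and $N_i(w,z)=P_i^{\ga\al\bt}\p_\ga w\,\p_\al\p_\bt z$. The real constants $P_i^{\ga\al\bt}=P_i^{\ga\bt\al}$ obey the null condition
\begin{equation}\label{null}
P_i^{\ga\al\bt}\xi_\ga\xi_\al\xi_\bt=0\quad\text{whenever }\xi_0^2=\xi_1^2+\xi_2^2 .
\end{equation}
Greek indices run over $0,1,2$ and are raised with ${\bf g}=\mathrm{diag}(-1,1,1)$. The indices $j,k$ run over $1,2$, and repeated indices are summed. We write $\jb{x}=(1+|x|^2)^{1/2}$, and $A\ls B$ means $A\le CB$.

We begin with earlier work. The null condition is due to Klainerman \cite{K} and Christodoulou \cite{Ch}. Alinhac \cite{Al} introduced the ghost weight to treat quasilinear wave equations in two dimensions with compactly supported data, and the support assumption was removed in \cite{CLM,HY}. For wave-Klein-Gordon systems we refer to \cite{Geo,Kat} in three dimensions and to \cite{M17,M21,D,DMY} in two. Data with very weak decay have been treated for Klein-Gordon equations by Hou-Yin \cite{HY2}, and for cubic wave systems in $\R^{1+3}$ by Gao-Li-Yin \cite{GLY}.

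Three works deal with \eqref{sys} itself. Stingo \cite{St} proved global existence for mildly decaying data in a model case with a $Q_0$ nonlinearity. Ifrim-Stingo \cite{IS} allowed all null forms and proved almost global existence, using two Lorentz vector fields and hence weights up to $|x|^2$. They also announced a global result, of which we have not found a published proof. Zhang \cite{Z} proved global existence for all null forms and compactly supported data, with scattering at a loss of five derivatives. Our aim is to determine how much decay of the data is needed.

Write $U=(u,v)$ and $U[t]=(u,\p_tu,v,\p_tv)(t)$. Let $\cX_l$ be the space of Cauchy data, with $u_0$ taken modulo constants, normed by
\[
\|U[0]\|_{\cX_l}=\|{\bf d}\|_{H^l(\R^2)},\qquad {\bf d}:=(\nabla u_0,u_1,v_0,\nabla v_0,v_1).
\]
The letter $Z$ stands for any of $L_j=x_j\p_t+t\p_j$ and $\Omega=x_1\p_2-x_2\p_1$. Our results are the following.

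\begin{thm}\label{thm1}
Assume \eqref{null}. Let $\frac12<a\le1$ and $0<\delta<1$, let $N\ge800/(a-\frac12)$ be an integer, and put $n=\lfloor N/2\rfloor$. There are $\ep_0,C>0$ such that, if
\begin{equation}\label{data}
\|{\bf d}\|_{H^N}+\|\jb{x}^a{\bf d}\|_{H^{n+1}}\le\ep\le\ep_0,
\end{equation}
then \eqref{sys} has a unique global solution with $U[\cdot]\in C([0,\infty);\cX_N)$. It satisfies
\[
\|U[t]\|_{\cX_N}\le C\ep\jb{t}^{C\ep},\quad \|U[t]\|_{\cX_{N-\delta}}\le C\ep,\quad
|\p u|\le C\ep\jb{t}^{-1/2},\quad |v|\le C\ep\jb{t}^{-a+\delta},
\]
and there is a solution $U^*$ of the free system with $\|U[t]-U^*[t]\|_{\cX_{N-\delta}}\to0$ as $t\to\infty$.

For $a=1$, the hypothesis \eqref{data} may be replaced by
\begin{equation}\label{data2}
\|U[0]\|_{\cX_N}+\sum_Z\|(ZU)[0]\|_{\cX_n}\le\ep\le\ep_0,
\end{equation}
where $(ZU)[0]$ is computed from the data and the equations.
\end{thm}

\begin{thm}\label{thm2}
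Put $\p_q=\frac12(\p_1-\p_t)$ and consider \eqref{sys} with
\begin{equation}\label{ex}
N_2(w,z)=\p_qw\,\p_q\p_2z-\p_2w\,\p_q^2z,\qquad N_1(w,z)=N_2(w,z)+\p_qw\,\Box z,
\end{equation}
which satisfy \eqref{null}. For every $a<\frac12$, $N\in\mathbb N$ and $\ep>0$, there are data in $C_c^\infty(\R^2)$ with $\|\jb{x}^a{\bf d}\|_{H^N}\le\ep$ and a time $T<\infty$ such that \eqref{sys} has no $C^3$ solution on $[0,T]\times\R^2$.
\end{thm}

Thus $a=1/2$ is the threshold for small data global existence in the class \eqref{sys}--\eqref{null}. Condition \eqref{data2} involves only the part of the energy of \cite{IS} with at most one Lorentz field. So Theorem \ref{thm1} gives the global existence announced there whenever that energy is initially small, provided the order of regularity is high enough.

We do not decide the endpoint $a=1/2$, and particular null forms may have a lower threshold. We have not tried to make $N$ small. For compactly supported data, \cite{Z} needs only $N\ge14$, and it also gives $|v|\ls t^{-1}$ and decay of $u$ itself.

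\medskip
\noindent{\bf Difficulties and key ideas.}
For $a<1$ the energy of $ZU$ may be infinite, so the usual pointwise estimates of null forms are unavailable. Moreover, $v$ decays only slightly faster than $t^{-1/2}$. As in \cite{IS}, we show that the energy of the linearized equation grows by at most a factor $1+C\ep$ on each dyadic time interval. We do so by two bilinear $L^2$ estimates, each of which costs just over half a power of $\jb{x}$.

First, we write a free wave as a superposition of spherical waves, and use Alinhac's ghost weight on the light cones with \emph{all} vertices. Pairing a superposition of waves with characteristic energies is an idea from \cite{Ta,KRT}. Second, we treat a Klein-Gordon factor by an interaction Morawetz functional, regularized at the scale $T/R$ for the part of the data at distance $R$ from the origin. Such functionals come from \cite{CKSTT,PV} and were applied to quasilinear flows in \cite{IT}.

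To propagate the fractional weight, we approximate $U$ by solutions $U^R$ with truncated data and estimate $U^{2R}-U^R$ and $ZU^R$, in the spirit of Bona-Smith \cite{BS}. At low order we use the nonlinear transformation found by Zhang \cite{Z}.

For Theorem \ref{thm2} we start from the exact solution $(4x_2e^{t-x_1},0)$, which compresses one family of characteristics for all time. The relevant part of its data is small when $a<1/2$. A perturbation independent of $x_2$ then forms a shock by the classical crossing of characteristics \cite{J}.

Section \ref{sP} fixes notation and collects standard facts. Section \ref{sL} contains the bilinear estimates and the transformation. Theorem \ref{thm1} is proved in Sections \ref{sG} and \ref{sS}, and Theorem \ref{thm2} in Section \ref{sB}.

\section{Preliminaries}\label{sP}

\subsection{Notations}

Until the end of Section \ref{sS} we fix
\[
\eta=\tfrac1{10}(a-\tfrac12),\qquad b=\tfrac12+\eta,\qquad\text{so that }a-b=9\eta .
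\]
For a pair $W=(W^u,W^v)$ put $\cD W=(\p W,W^v)$ and $E_l(W,t)=\sum_{|I|\le l}\|\p^I\cD W(t)\|_{L^2}$, where $\p^I$ is a spacetime derivative. Let
\[
M=\mathrm{diag}(0,1),\quad \cL=-\Box+M,\quad\Lambda=\mathrm{diag}(|D|,\jb{D}),\quad
\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad D=-i\nabla .
\]
Then \eqref{sys} reads
\begin{equation}\label{vec}
\cL U=F=h^{\al\bt}[U]\,\sigma\p_\al\p_\bt U,\qquad h^{\al\bt}[U]=P_1^{\ga\al\bt}\p_\ga v+P_2^{\ga\al\bt}\p_\ga u .
\end{equation}
The \emph{profile} of $W$ is $e^{-it\Lambda}(\p_t+i\Lambda)W$. For real $W$ its $H^l$ norm equals $\|\cD W\|_{H^l}$. We set
\[
\|g\|_{\cW^l}=\|g\|_{H^l}+\|\Lambda(xg)\|_{H^l},\qquad [g]_l=\|g\|_{H^l}^{1-b}\|g\|_{\cW^l}^b,\qquad [g]=[g]_{10}.
\]
Here $\Lambda(xg)$ is defined on the Fourier side for $\xi\ne0$. For a scalar $g$, $\Lambda$ is $|D|$ or $\jb D$ according as $g$ generates the first or the second of the free solutions
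\[
w_g=|D|^{-1}e^{it|D|}g,\qquad \psi_g=\jb D^{-1}e^{it\jb D}g .
\]
A derivative $\p^J$ of either is a solution of the same kind, generated by some $g'$ with $[g']\ls[g]_{10+|J|}$.

Mixed norms such as $L^2L^2$ are always taken over $I_T\times\R^2$, where $I_T=[T/2,T]$ and $T\ge2$. For $y\in\R^2$ let
\[
q_y=t-|x-y|,\qquad\omega_y=\frac{x-y}{|x-y|},\qquad\bar\p_y=\nabla+\omega_y\p_t .
\]
The letter $Q$ denotes any of $Q_0(w,z)=\p^\al w\,\p_\al z$ and $Q_{\al\bt}(w,z)=\p_\al w\,\p_\bt z-\p_\bt w\,\p_\al z$. Our two spacetime norms are
\begin{align*}
\cF(\phi)&=\|\p\phi\|_{L^\infty L^2}+\sup_{y\in\R^2,\,c\in\R}\|\jb{q_y-c}^{-1}\bar\p_y\phi\|_{L^2L^2},\\
\cK(\phi)&=T^{1/2}\sup_{[g]\le1}\max_{\al,\bt}\|Q_{\al\bt}(\psi_g,\phi)\|_{L^2L^2}.
\end{align*}
For any function $\vartheta\ge0$ on $\R$ we have
\begin{equation}\label{flux}
\int_{I_T}\!\int\vartheta(q_y)|\bar\p_y\phi|^2\,dx\,dt\ls\cF(\phi)^2\sum_{c\in\mathbb Z}\sup_{[c,c+1]}\vartheta .
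\end{equation}

\subsection{Dispersive and Sobolev inequalities}

\begin{lem}[See \cite{Br,Ho,KT}]\label{disp}
For $t\ge0$, $\chi\in C_c^\infty(\R^2\setminus\{0\})$, any symbol $m$ of order $-3$, and $2\le p<\infty$,
\begin{gather}
\Big|\int e^{i(x\cdot\xi+t|\xi|)}\chi(\xi)\,d\xi\Big|\ls\jb t^{-1/2}\jb{t-|x|}^{-3},\qquad
\Big|\int e^{i(x\cdot\xi+t\jb\xi)}m(\xi)\,d\xi\Big|\ls\jb t^{-1},\label{ker}\\
\|e^{it\jb D}g\|_{L^p}\ls\jb t^{-1+2/p}\|\jb D^3g\|_{L^{p'}},\qquad
\|e^{it\jb D}g\|_{L^2L^p}\ls T^{1/p}\|g\|_{H^2}.\label{str}
\end{gather}
\end{lem}

The last bound is the non-endpoint Strichartz estimate followed by H\"older's inequality in time. Since $\jb x^{-b}\in L^4$, the case $p=4$ of the preceding one and Sobolev embedding give
\begin{equation}\label{kgdec}
\|\psi_g(t)\|_{L^4\cap L^\infty}\ls\jb t^{-1/2}[g].
\end{equation}

\begin{lem}
If $f$ is the profile of $W$, then
\begin{equation}\label{boost}
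(\p_t+i\Lambda)L_jW=ie^{it\Lambda}\Lambda(x_jf)+x_j\cL W .
\end{equation}
For functions on $\R^2$ and $1/p_0+1/p_1+1/p_2=1$,
\begin{gather}
|x||\phi(x)|^2\ls\|\phi\|_{H^1}\big(\|\phi\|_{H^1}+\|\Omega\phi\|_{H^1}\big),\label{sob}\\
\big|\big([\chi,\jb D]g_1,g_2\big)_{L^2}\big|\ls\|\nabla\chi\|_{L^{p_0}}\|g_1\|_{W^{2,p_1}}\|g_2\|_{W^{2,p_2}}.\label{comm}
\end{gather}
\end{lem}

\begin{proof}
The identity \eqref{boost} follows by taking Fourier transforms and using $\p_t^2W=-\Lambda^2W+\cL W$. For \eqref{sob}, bound $|\phi|^2$ on a circle by $C\int(|\phi|^2+|\phi\,\Omega\phi|)\,d\theta$ and integrate the radial derivative of this quantity from $|x|$ to $\infty$. For \eqref{comm}, write
\[
[\chi,\jb D]=[\chi,1-\Delta]\jb D^{-1}+(1-\Delta)[\chi,\jb D^{-1}].
\]
Integrate by parts, and use that the kernel $e^{-|x|}/(2\pi|x|)$ of $\jb D^{-1}$ is integrable with a finite first moment.
\end{proof}

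\subsection{Estimates of null forms}

\begin{lem}\label{nf}
Let $P^{\ga\al\bt}$ satisfy the null condition and put $N(w,z)=P^{\ga\al\bt}\p_\ga w\,\p_\al\p_\bt z$.
\begin{itemize}
\item[i)] We have $|Q(w,z)|\ls|\bar\p_yw||\p z|+|\p w||\bar\p_yz|$ and
\[
(t+|x|)|Q_{\al\bt}(w,z)|\ls\sum_Z\big(|Zw||\p z|+|\p w||Zz|\big).
\]
\item[ii)] $N(w,z)$ is a linear combination of terms $Q(w,\p z)$, and $P^{\ga\al\bt}\p_\ga\p_\al w\,\p_\bt z$ is one of terms $Q(\p w,z)$. Also, $P^{\ga\al\bt}\p_\ga w\,\p_\al z\,\p_\bt z'$ is a combination of terms $Q(w,z)\p z'$ and $Q(w,z')\p z$.
\item[iii)] $ZN(w,z)=N(Zw,z)+N(w,Zz)+N'(w,z)$, where $N'$ satisfies the null condition. The same rule holds within the span of the $Q_{\al\bt}$.
\item[iv)] $\Box w\,\p_\al\p_\bt z=Q_{\mu\al}(\p^\mu w,\p_\bt z)+Q_{\mu\bt}(\p_\al w,\p^\mu z)+\p_\al\p_\bt w\,\Box z$.
\end{itemize}
\end{lem}

\begin{proof}
Parts i) and iii) are classical \cite{Geo,Ho}, and iv) is checked by expanding. For ii), single out one slot of the tensor $P$. Let $\mathcal S$ be the span of the tensors which, in this slot and one other, are antisymmetric or a multiple of ${\bf g}$. The two transpositions involving the chosen slot generate all permutations, so $P$ equals its symmetrization modulo $\mathcal S$. By the null condition, $P(\xi,\xi,\xi)$ is $\xi^\al\xi_\al$ times a linear form. Hence the symmetrization lies in $\mathcal S$, and so does $P$. Choosing the slot $\ga$ gives the first and third claims, and the slot $\bt$ gives the second.
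\end{proof}

\section{Main lemmas}\label{sL}

\subsection{Interaction with a free wave}

\begin{lem}\label{wave}
For any $g$ and any function $\phi$ on $I_T\times\R^2$,
\[
\|\p w_g\|_{L^\infty L^\infty}\ls T^{-1/2}[g],\qquad \|Q(w_g,\phi)\|_{L^2L^2}\ls T^{-1/2}[g]\,\cF(\phi).
\]
\end{lem}

\begin{proof}
By Bernstein's inequality, frequencies $\ls1/T$ contribute $O(T^{-1}\|g\|_{L^2})$ to $\p w_g$, which is acceptable in both estimates. For dyadic $\mu\in(1/T,1)$ let $g_\mu$ be the Littlewood-Paley piece of $g$ at frequency $\mu$. Let $g_1$ be $\jb D^{10}$ applied to the remaining high frequency part. Then
\[
\sum_\mu\|g_\mu\|_{L^2}^2\ls\|g\|_{H^{10}}^2,\qquad\sum_\mu\|\jb{\mu x}g_\mu\|_{L^2}^2\ls\|g\|_{\cW^{10}}^2 .
\]
The corresponding part of $w_g$ is a convolution $K_\mu(t)*g_\mu$, and on $I_T$
\begin{equation}\label{Kmu}
|\p K_\mu|+\mu T|\bar\p_0K_\mu|\ls\mu^{3/2}T^{-1/2}\jb{\mu q_0}^{-2}.
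\end{equation}
Here $\bar\p_0$ and $q_0$ refer to $y=0$. The bound on $\p K_\mu$ is \eqref{ker} rescaled, and summed over the high frequencies when $\mu=1$. For the other term use $t\bar\p_0=(L_1,L_2)+q_0\omega_0\p_t$, noting that $\mu L_jK_\mu$ is a kernel of the same type as $\p K_\mu$.

For dyadic $\lambda\ge1$ let $g_{\mu\lambda}$ be the restriction of $g_\mu$ to $\lambda\le\jb{\mu y}<2\lambda$. Put $w_{\mu\lambda}=K_\mu*g_{\mu\lambda}$ and $c_{\mu\lambda}=\|g_{\mu\lambda}\|_{L^2}$. Then
\[
c_\lambda:=\Big(\sum_\mu c_{\mu\lambda}^2\Big)^{1/2}\ls\lambda^{-b}[g].
\]
A circle meets a disc of radius $r$ in length at most $2\pi r$. Therefore
\begin{equation}\label{circle}
\int_{|y|\le2\lambda/\mu}\jb{\mu q_y}^{-2}\,dy\ls\lambda\mu^{-2}.
\end{equation}
By Cauchy-Schwarz, $|\p w_{\mu\lambda}|\ls T^{-1/2}(\mu\lambda)^{1/2}c_{\mu\lambda}$. Summing proves the first estimate.

Fix $\lambda$ and let $A_\mu=T^{1/2}|Q(w_{\mu\lambda},\phi)|$. By \eqref{Kmu} and Lemma \ref{nf} i),
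\begin{equation}\label{Amu}
A_\mu\ls\mu^{3/2}\int|g_{\mu\lambda}(y)|\jb{\mu q_y}^{-2}\big(|\bar\p_y\phi|+(\mu T)^{-1}|\p\phi|\big)\,dy .
\end{equation}
Cauchy-Schwarz and \eqref{circle} give
\[
A_\mu^2\ls\lambda\int|g_{\mu\lambda}(y)|^2\,\mu\jb{\mu q_y}^{-2}\big(|\bar\p_y\phi|^2+(\mu T)^{-2}|\p\phi|^2\big)\,dy .
\]
Integrating in $(t,x)$ and using \eqref{flux} and $\mu T\ge1$, we obtain
\begin{equation}\label{A1}
\|A_\mu\|_{L^2L^2}\ls\lambda^{1/2}c_{\mu\lambda}\cF(\phi).
\end{equation}

It remains to sum in $\mu$. On the support of $g_{\mu\lambda}$ we have $\jb{\mu q_y}^{-1}\ls\lambda\jb{\mu q_0}^{-1}$. Considering $|x|\ge T/4$ and $|x|<T/4$ separately, we also find $|\omega_y-\omega_0|\ls\lambda\jb{\mu q_0}/(\mu T)$. As $\|g_{\mu\lambda}\|_{L^1}\ls\lambda\mu^{-1}c_{\mu\lambda}$, \eqref{Amu} implies
\begin{equation}\label{A2}
A_\mu\ls\lambda^4c_{\mu\lambda}\,\mu^{1/2}\big(\jb{\mu q_0}^{-1}|\bar\p_0\phi|+(\mu T)^{-1}|\p\phi|\big).
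\end{equation}
Call $\mu$ exceptional at $(t,x)$ if $\mu T\le\lambda^8$ or $\lambda^{-8}\le\mu\jb{q_0}\le\lambda^8$. At each point there are $O(\log2\lambda)$ such values. By Cauchy-Schwarz and \eqref{A1}, the sum of the exceptional $A_\mu$ has $L^2L^2$ norm $\ls(\lambda\log2\lambda)^{1/2}c_\lambda\cF(\phi)$.

By \eqref{A2}, the sum of the others is $\ls\theta(q_0)|\bar\p_0\phi|+T^{-1/2}c_\lambda|\p\phi|$, where
\[
\theta(q)=\jb q^{-1/2}\sum_{\mu\jb q\notin[\lambda^{-8},\lambda^8]}\lambda^4\min\big\{\mu\jb q,(\mu\jb q)^{-1}\big\}^{1/2}c_{\mu\lambda}.
\]
Young's inequality on dyadic scales gives $\sum_{c\in\mathbb Z}\sup_{[c,c+1]}\theta^2\ls c_\lambda^2$. So this part has norm $\ls c_\lambda\cF(\phi)$ by \eqref{flux}. The sum over $\lambda$ converges because $b>1/2$.
\end{proof}

\subsection{Energy and interaction estimates}

We now bound $\cF$ and $\cK$ for solutions of the linear system with variable coefficients.

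\begin{lem}\label{energy}
Let $h^{\al\bt}=h^{\bt\al}$ be real functions with $|h|+|\p h|\le T^{-1/2}$ on $I_T\times\R^2$, and let the real pair $\phi$ solve $\cL\phi-h^{\al\bt}\sigma\p_\al\p_\bt\phi=G$. Put
\begin{gather*}
\mathfrak L=\p^\al\phi\cdot\p_\al\phi+|\phi^v|^2,\qquad H=h^{\al\bt}\sigma\p_\al\phi\cdot\p_\bt\phi,\\
\Theta^{\al\mu}=(\p^\al\phi+h^{\al\bt}\sigma\p_\bt\phi)\cdot\p^\mu\phi-\tfrac12{\bf g}^{\al\mu}(\mathfrak L+H),\\
\cR^\mu=(G-\p_\al h^{\al\bt}\sigma\p_\bt\phi)\cdot\p^\mu\phi+\tfrac12\p^\mu h^{\al\bt}\sigma\p_\al\phi\cdot\p_\bt\phi .
\end{gather*}
Then $\p_\al\Theta^{\al\mu}=-\cR^\mu$ and $\Theta^{00}=\frac12|\cD\phi|^2+O(|h||\p\phi|^2)$. Moreover,
\begin{align}
\cF(\phi)^2&\ls\|\cD\phi\|_{L^\infty L^2}^2+\|\cR\|_{L^1L^1}+\|H\|_{L^1L^1},\label{Fest}\\
\cK(\phi)^2&\ls\cE^2:=\|(\phi,\p\phi)\|_{L^\infty L^2}^2+\|\cR\|_{L^1L^1}+T\|G\|_{L^\infty L^2}^2.\label{Kest}
\end{align}
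\end{lem}

\begin{proof}
The divergence identity follows on multiplying
\begin{equation}\label{div}
-\p_\al(\p^\al\phi+h^{\al\bt}\sigma\p_\bt\phi)+M\phi=G-\p_\al h^{\al\bt}\sigma\p_\bt\phi
\end{equation}
by $\p^\mu\phi$, and the formula for $\Theta^{00}$ is immediate.

Let $\nu=\p q_y=(1,-\omega_y)$. Since $\nu_\al\p_t\phi=\p_\al\phi+O(|\bar\p_y\phi|)$,
\[
\nu_\al\Theta^{\al0}=\tfrac12\big(|\bar\p_y\phi|^2+|\phi^v|^2-H\big)+O(|h||\p\phi||\bar\p_y\phi|).
\]
Integrate $\p_\al\Theta^{\al0}=-\cR^0$ against $\arctan(q_y-c)$. The last error term contributes at most $C\|\p\phi\|_{L^\infty L^2}\|\jb{q_y-c}^{-1}\bar\p_y\phi\|_{L^2L^2}$, and \eqref{Fest} follows. We prove \eqref{Kest} in two steps.

\smallskip
\emph{Step 1: an interaction inequality.} Let $z=e^{it\jb D}g$ with $\|g\|_{H^5}\le1$. Let $1\le R\le T$ and $\ell=T/R$, and put
\[
\mathcal Q_j(t,x,x')=\p_tz(t,x')\,\p_j\phi(t,x)-\p_jz(t,x')\,\p_t\phi(t,x).
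\]
We claim that
\begin{equation}\label{mor}
\int_{I_T}\!\iint\ell^{-1}\jb{(x-x')/\ell}^{-3}|\mathcal Q|^2\,dx\,dx'\,dt\ls R^\eta\cE^2 .
\end{equation}
Set
\[
S^{\al\mu}=\p^\al\phi\cdot\p^\mu\phi,\qquad S_z^{\al\mu}=\mathrm{Re}(\p^\al z\,\p^\mu\bar z),\qquad
\mathfrak L_z=\p^\al z\,\p_\al\bar z+|z|^2=\p_\al\mathrm{Re}(\bar z\,\p^\al z).
\]
The tensor $\Theta_z=S_z-\frac12{\bf g}\mathfrak L_z$ is divergence free. Let $\varphi(x)=(\ell^2+|x|^2)^{1/2}$, and denote its derivatives by subscripts. Then $|\nabla^i\varphi|\ls(\ell+|x|)^{1-i}$ and $(\varphi_{jk})\ge\ell^{-1}\jb{x/\ell}^{-3}\,\mathrm{Id}$. The functional
\[
\mathcal I(t)=\iint\varphi_j(x-x')\big(\Theta^{0j}(x)\Theta_z^{00}(x')-\Theta^{00}(x)\Theta_z^{0j}(x')\big)\,dx\,dx'
\]
is $O(\cE^2)$, and the two divergence identities give
\[
\mathcal I'(t)=\iint\varphi_{jk}\big(\Theta^{kj}\Theta_z^{00}-\Theta^{0j}\Theta_z^{k0}-\Theta^{k0}\Theta_z^{0j}+\Theta^{00}\Theta_z^{kj}\big)\,dx\,dx'+O(\|\cR(t)\|_{L^1}).
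\]
If $\Theta,\Theta_z$ are replaced by $S,S_z$, the integrand becomes $\varphi_{jk}\mathrm{Re}(\mathcal Q_j\cdot\overline{\mathcal Q_k})$, which dominates the integrand in \eqref{mor}. Making first the one replacement and then the other produces errors of the forms
\begin{equation}\label{errs}
\int O(|h||\p\phi|^2)A\,dx,\qquad\int\mathfrak L\,A\,dx,\qquad\int S^{\al\mu}\,\p A\,dx,
\end{equation}
where $A=\varphi_{jk}*(z_1\bar z_2)$ and $z_1,z_2\in\{z,\p_\al z\}$.

Let $p=2/\eta$ and $B(t)=\ell^{-2/p}\|z(t)\|_{W^{3,p}}$. Then
\begin{equation}\label{AB}
\|A\|_{L^\infty}\ls\min\{1,B\},\qquad\|\p A\|_{L^\infty}\ls B^2,\qquad\int_{I_T}B^2\,dt\ls(T/\ell^2)^{2/p}\le R^\eta .
\end{equation}
The first bound is H\"older's inequality, since $\nabla^2\varphi$ is bounded and has norm $\ls\ell^{-2/p}$ in $L^{2p/(p-2)}$. The second uses $\|\nabla^3\varphi\|_{L^{p/(p-2)}}\ls\ell^{-4/p}$. For the time derivative we apply \eqref{comm} to
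\[
\p_tA(x)=i\big([\varphi_{jk}(x-\cdot),\jb D]z_1,z_2\big)_{L^2}.
\]
The third bound is \eqref{str}.

Multiplying \eqref{div} by $\phi$ shows that $\mathfrak L=\p_\al J^\al+r$, with $\|J\|_{L^\infty L^1}\ls\cE^2$ and $\|r\|_{L^\infty L^1}\ls T^{-1/2}\cE^2$. We use this to integrate by parts in the second term of \eqref{errs}. By \eqref{AB}, the time integrals of all three errors are then
\[
\ls\cE^2\Big(1+\int_{I_T}(T^{-1/2}B+B^2)\,dt\Big)\ls R^\eta\cE^2 .
\]
This proves \eqref{mor}.

\smallskip
\emph{Step 2: passage to the diagonal $x'=x$.} Let $[g]\le1$. Because
\[
Q_{12}(\p_t\psi,\phi)=Q_{02}(\p_1\psi,\phi)-Q_{01}(\p_2\psi,\phi)\qquad\text{for }\psi=(i\jb D)^{-1}\psi_g,
\]
it suffices to estimate $Q_{0j}(\psi_g,\phi)$. Take a smooth dyadic partition of unity $(\theta_R)_{R\ge1}$, with $\theta_R$ supported where $|x|\le2R$ and $\jb x\gtrsim R$. Take a real Schwartz function $\chi$ with $\chi\ge1$ on $|x|\le2$ and $\hat\chi$ supported in the unit disc, and put $\chi_R=\chi(\cdot/R)$. Define
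\[
g_R=\chi_R^{-1}\theta_R\jb D^4g,\qquad z_R=e^{it\jb D}g_R,\qquad \Gamma_R=\jb D^{-5}e^{it\jb D}\chi_Re^{-it\jb D}.
\]
Then $\|g_R\|_{H^5}\ls R^{-b}$ and $\psi_g=\sum_R\psi_R$, where $\psi_R=\Gamma_Rz_R$. We show that
\begin{equation}\label{piece}
T^{1/2}\|Q_{0j}(\psi_R,\phi)\|_{L^2L^2}\ls R^{-\eta/2}\cE,
\end{equation}
which sums to \eqref{Kest}. For $R>T$ this follows from $\|\p\psi_R\|_{L^2L^\infty}\ls T^{\eta/2}R^{-b}$, a consequence of \eqref{str} and Sobolev embedding.

Let $R\le T$ and $\ell=T/R$. By \eqref{ker}, the kernel $k_t$ of $\jb D^{-5}e^{it\jb D}$ satisfies $\|k_t\|_{W^{2,\infty}}\ls1/T$. Hence the kernel of $\Gamma_R$ obeys
\[
\|\Gamma_R(x,\cdot)\|_{L^2}\ls T^{-1}\|\chi_R\|_{L^2}\ls\ell^{-1}.
\]
It is also given by
\[
\Gamma_R(x,x')=C\int\hat\chi_R(\zeta)e^{ix'\cdot\zeta}\int e^{i(x-x')\cdot\xi+it(\jb\xi-\jb{\xi-\zeta})}\jb\xi^{-5}\,d\xi\,d\zeta .
\]
Here $|\zeta|\le1/R$, so all $\xi$-derivatives of $t(\jb\xi-\jb{\xi-\zeta})$ are $O(\ell)$. Three integrations by parts give $|\Gamma_R(x,x')|\ls|x-x'|^{-3}$ when $|x-x'|\ge C\ell$. Combining the two bounds by Cauchy-Schwarz, we get for every function $z$
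\begin{equation}\label{repro}
|\Gamma_Rz(x)|^2\ls\ell^{-2}\int\jb{(x-x')/\ell}^{-3}|z(x')|^2\,dx'.
\end{equation}

The difference $\p_\al\psi_R-\Gamma_R\p_\al z_R$ equals $k_t*(g_R\,\p_j\chi_R)$ for $\al=j$, and $ik_t*([\jb D,\chi_R]g_R)$ for $\al=0$. Since $\|\nabla\chi_R\|_{L^2}\ls1$, it is $O(T^{-1}R^{-b})$ pointwise; for $\al=0$ use \eqref{comm} with exponents $(2,2,\infty)$. Now apply \eqref{repro}, for fixed $(t,x)$, to the function $\mathcal Q_j(t,x,\cdot)$ formed with $z_R$. Together with \eqref{mor} this yields
\[
\|Q_{0j}(\psi_R,\phi)\|_{L^2L^2}^2\ls(\ell^{-1}R^\eta+T^{-1})R^{-2b}\cE^2\ls T^{-1}R^{-\eta}\cE^2,
\]
which is \eqref{piece}.
\end{proof}

\subsection{Nonlinear transforms}

The following transformation is Zhang's \cite[Lemma 3.2]{Z}. We need the fact that the quadratic terms it leaves are strong null forms in the sense of Georgiev \cite{Geo}.

\begin{lem}\label{transf}
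Let $U$ solve \eqref{sys}, and put
\[
\tilde U=\big(u+\tfrac14N_1(v,v)+N_2(u,v),\ v-N_2(u,u)\big).
\]
The components of $\tilde F:=\cL\tilde U$ are linear combinations of terms
\begin{equation}\label{terms}
Q_{\al\bt}(\p^IU,\p^JU)\quad(1\le|I|,|J|\le2),\qquad \p^IF\,\p^JU\quad(|I|\le2,\ 1\le|J|\le3),
\end{equation}
where $U$ and $F$ stand for any of their components.
\end{lem}

\begin{proof}
Write $\equiv$ for equality modulo such terms. Modulo the first kind we may exchange a derivative on one factor with a derivative on the other. Modulo the second kind we may replace $\Box u$ by $0$ and $\Box v$ by $v$. Thus
\begin{gather*}
\p_\ga v\,\p_\al\p_\bt u\equiv\Box\p_\ga v\,\p_\al\p_\bt u\equiv\p_\al\p_\bt\p_\ga v\,\Box u\equiv0,\\
\p_\ga\p^\mu u\,\p_\mu\p_\al\p_\bt U\equiv\Box u\,\p_\ga\p_\al\p_\bt U\equiv0,\\
\p_\ga\p^\mu v\,\p_\mu\p_\al\p_\bt v\equiv\p_\ga\p_\al v\,\p_\bt\Box v\equiv\p_\al\p_\bt v\,\p_\ga\Box v\equiv\p_\ga v\,\p_\al\p_\bt v .
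\end{gather*}
By the Leibniz rule these give $N_1(v,u)\equiv0$, $\Box N_2(u,u)\equiv0$, $\Box N_2(u,v)\equiv N_2(u,v)$ and $\Box N_1(v,v)\equiv4N_1(v,v)$. Hence $\cL\tilde U\equiv0$.
\end{proof}

\section{Proof of the global existence}\label{sG}

\subsection{Bootstrap assumption}

Let $\chi\in C_c^\infty(\{|x|<2\})$ equal $1$ on the unit disc. For $R=1,2,4,\dots$, let $U^R$ be the solution of \eqref{sys} with data $\chi(x/R)(u_0-c_R,u_1,v_0,v_1)$, where $c_R$ is the mean of $u_0$ over $R\le|x|\le2R$. By \eqref{data} and Poincar\'e's inequality, $U^R[0]\to U[0]$ in $\cX_n$ and
\begin{equation}\label{init}
E_N(U^R,t)+R^aE_n(U^{2R}-U^R,t)+R^{a-1}E_n(ZU^R,t)\ls\ep
\end{equation}
at $t=0$. Under \eqref{data2} we take $U^R=U$ for all $R$, and \eqref{init} again holds.

In the unknowns $u\pm v$ the principal part of \eqref{sys} is diagonal, so the standard local theory applies; see \cite[Section 6.4]{Ho} and \cite[Theorem 1]{IS}. A solution continues, and keeps its regularity, as long as $\p U$ is small and $\p^2U$ is bounded. The usual energy estimates give \eqref{init} for $0\le t\le2$.

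We fix $R_*$ and redefine $U^R=U^{R_*}$ for $R\ge R_*$, so that only finitely many solutions occur. We also mollify the data. Both operations preserve \eqref{init}, and all bounds below are uniform in them.

Let $f^R$ be the profile of $\tilde U^R$, so that $\p_tf^R=e^{-it\Lambda}\tilde F^R$. Put $m=n-5$ and $\ep_1=C_1\ep$. We assume that, for all $R$, $0\le t\le t_*$ and $2\le T\le t_*$,
\begin{gather}
E_N(U^R,t)\le\ep_1\jb t^\eta,\qquad\sum_{|I|\le n}\|\p^I\cD U^R(t)\|_{L^\infty}\le\ep_1\jb t^{-1/2},\label{B1}\\
\|(f^{2R}-f^R)(t)\|_{H^m}+R^{-1}\|f^R(t)\|_{\cW^m}\le\ep_1R^{-a}\jb t^\eta,\label{B2}\\
T^{1/2}\|\p_t(f^{2R}-f^R)\|_{L^2H^m}+TR^{-1}\|\p_tf^R\|_{L^2H^m}\le\ep_1R^{-a}T^\eta.\label{B3}
\end{gather}

\begin{prop}\label{boot}
If $C_1$ is large and then $\ep$ is small, \eqref{B1}--\eqref{B3} hold for $t_*=2$. Whenever they hold for some $t_*\ge2$, they hold with $\ep_1/2$ in place of $\ep_1$.
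\end{prop}

The rest of this section proves the proposition. Implied constants do not depend on $C_1$, and we assume $\ep_1^2\le\ep$.

\subsection{Decomposition into free waves}

\begin{lem}\label{coef}
Let $U=(u,v)$ be any of the $U^R$, and let $2\le T\le t_*$ and $|J|\le n+10$. For every function $\phi$,
\begin{align}
\|\p^J\cD U\|_{L^\infty L^\infty}+\|\p^Jv\|_{L^\infty L^4}&\ls\ep_1T^{-1/2},\label{C1}\\
\|Q(\p^Ju,\phi)\|_{L^2L^2}&\ls\ep_1T^{-1/2}\cF(\phi),\label{C2}\\
\|Q_{\al\bt}(\p^Jv,\phi)\|_{L^2L^2}&\ls\ep_1T^{-1/2}(\cF+\cK)(\phi),\label{C3}\\
\|\p^Jv\,\p^2\phi\|_{L^2L^2}&\ls\ep_1T^{-1/2}(\cF+\cK)(\p\phi)+\ep_1\|\Box\phi\|_{L^\infty L^2}.\label{C4}
\end{align}
\end{lem}

\begin{proof}
Lowering $R_*$ preserves \eqref{B1}--\eqref{B3}, so we may take $U=U^{R_*}$. Write $f=f^{R_*}$ and $\bar n=n+30$. We first show that, on $I_T$,
\begin{equation}\label{dec}
f(t)=\sum_\nu e^{i\tau_\nu t}g_\nu+O_{H^{\bar n}}(\ep_1/T),\qquad\sum_\nu[g_\nu]_{\bar n}\ls\ep_1,
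\end{equation}
with $\tau_\nu\in\R$ and $g_\nu$ independent of $t$.

For $S\ge1$ let $\Pi_S$ be a smooth cutoff to frequencies $\ls S^{\eta/35}$. It maps $H^m$ to $H^{\bar n}$, and $\cW^m$ to $\cW^{\bar n}$, with norm $\ls S^\eta$. By \eqref{B1}, $\|f^R(t)\|_{H^{N-2}}\ls E_N(U^R,t)$. Since $N\ge80/\eta$, it follows that
\begin{equation}\label{high}
\|(1-\Pi_S)f^R(t)\|_{H^{\bar n}}\ls\ep_1/S\qquad(t\le2S).
\end{equation}
Let $R(S)$ be the dyadic number in $[S^{1/2},2S^{1/2})$. For $S=T,T/2,\dots$, down to $S\in[1,2)$, put $G_S=\Pi_Sf^{R(S)}(S)$. By \eqref{B2}, \eqref{B3} and \eqref{high},
\[
\|G_S-G_{S/2}\|_{H^{\bar n}}+R(S)^{-1}\|G_S-G_{S/2}\|_{\cW^{\bar n}}\ls\ep_1S^{2\eta}R(S)^{-a}\qquad(S\ge2).
\]
Thus $[G_S-G_{S/2}]_{\bar n}\ls\ep_1S^{-5\eta/2}$, while $[G_S]_{\bar n}\ls\ep_1$ for the last value of $S$. By telescoping, $G_T$ has the form \eqref{dec} with all $\tau_\nu=0$.

Next, on $I_T$,
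\[
\Pi_Tf(t)-G_T=\Pi_T\big(f^{R(T)}(t)-f^{R(T)}(T)\big)+\sum_{R\ge R(T)}\Pi_T(f^{2R}-f^R)(t).
\]
Assign the value $R=R(T)$ to the first term. Each term $g(t)$ on the right then satisfies
\[
\|g\|_{L^\infty H^{\bar n}}+T^{1/2}\|\p_tg\|_{L^2H^{\bar n}}+R^{-1}\|g\|_{L^\infty\cW^{\bar n}}\ls A_R:=\ep_1T^{2\eta}R^{-a}.
\]
Extend $g$ by reflection to a $T$-periodic function, and expand it as $\sum_{\nu\in\mathbb Z}e^{2\pi i\nu t/T}g_\nu$. Parseval's identity gives
\[
\sum_\nu\big(\jb\nu^2\|g_\nu\|_{H^{\bar n}}^2+R^{-2}\|g_\nu\|_{\cW^{\bar n}}^2\big)\ls A_R^2 .
\]
By H\"older's inequality,
\[
\sum_{|\nu|\le T^2}[g_\nu]_{\bar n}\ls A_RR^b\Big(\sum_{|\nu|\le T^2}\jb\nu^{2b-2}\Big)^{1/2}\ls\ep_1T^{4\eta}R^{-9\eta},\qquad
\sum_{|\nu|>T^2}\|g_\nu\|_{H^{\bar n}}\ls\frac{A_R}T .
\]
Summing over $R\ge T^{1/2}$ and using \eqref{high} proves \eqref{dec}.

We have $\tilde U=\mathrm{Im}\,\Lambda^{-1}e^{it\Lambda}f$, $\p_t\tilde U=\mathrm{Re}\,e^{it\Lambda}f$ and $\p_t^2\tilde U=-\Lambda^2\tilde U+\tilde F$. Consequently, for $|J|\le n+18$,
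\begin{equation}\label{rep}
\p^J\cD U=\mathrm{Im}\sum_\nu e^{i\tau_\nu t}\,\p^J\cD\big(w_{g_\nu^u},\psi_{g_\nu^v}\big)+O_{L^4\cap L^\infty}(\ep_1/T)+\mathcal P_J .
\end{equation}
Here $\mathcal P_J$ comes from $U-\tilde U$ and $\tilde F$. It is a sum of products of two or three factors $\p^I\cD U$ with $|I|\le|J|+2$, at most one of which has $|I|>n$. The sum over $\nu$ is $O(\ep_1T^{-1/2})$ by Lemma \ref{wave} and \eqref{kgdec}.

By \eqref{B1} and Sobolev embedding, $\|\mathcal P_J\|_{L^2\cap L^\infty}\ls\ep_1^2T^{-1/2+\eta}$. Using the resulting bound for \eqref{rep} in $\mathcal P_J$ gives $\|\mathcal P_J\|_{L^\infty}\ls\ep_1^2T^{-1+\eta}$ for $|J|\le n+16$. Doing so once more gives
\begin{equation}\label{PJ}
\|\mathcal P_J\|_{L^\infty}\ls\ep_1^2/T,\qquad\|\mathcal P_J\|_{L^4}\ls\ep_1^2T^{-1/2}\qquad(|J|\le n+14).
\end{equation}
With \eqref{kgdec}, this proves \eqref{C1}.

In \eqref{C2}--\eqref{C4}, the terms of \eqref{rep} of size $\ep_1/T$ are handled by the $L^\infty L^2$ part of $\cF$. For the free waves, \eqref{C2} follows from Lemma \ref{wave} and \eqref{C3} from the definition of $\cK$. For \eqref{C4} we also use \eqref{kgdec} and Lemma \ref{nf} iv), with $w=\Box w$ a free Klein-Gordon solution.
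\end{proof}

\subsection{Improved estimates of energy up to the top order}

We treat three cases together:
\[
\text{(a) } W=U^R,\ l=N;\qquad\text{(b) } W=U^{2R}-U^R,\ l=n;\qquad\text{(c) } W=ZU^R,\ l=n.
\]
Let $\tilde W$ be $\tilde U^R$, $\tilde U^{2R}-\tilde U^R$ or $Z\tilde U^R$ respectively, and let $h=h[U^R]$. On $I_T$ define
\[
X(W)=\sup_{t\in I_T}E_l(W,t)+\cF(W)+\sum_{1\le|I|\le l}(\cF+\cK)(\p^IW).
\]
In cases (a) and (b), put $Y=X(W)$, $e(t)=E_l(W,t)$ and $(W_*,l_*)=(W,l)$. In case (c), put $Y=X(W)+X(U^R)$ and $e(t)=E_n(W,t)+E_N(U^R,t)$, and let $(W_*,l_*)$ stand for either $(W,n)$ or $(U^R,N)$. The letter $V$ denotes $U^R$ or $U^{2R}$.

\smallskip
\emph{Differentiated equations.} For $|I|\le l$, the pair $\phi=\p^IW$ solves $\cL\phi-h^{\al\bt}\sigma\p_\al\p_\bt\phi=G$. By \eqref{vec} and Lemma \ref{nf} iii), $G$ is a sum of terms
\begin{equation}\label{Gterms}
h_*^{\al\bt}[\p^JV]\,\sigma\p_\al\p_\bt\p^{K}W_*\quad(|K|\le l_*-1),\qquad
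h_*^{\al\bt}[\p^{K}W_*]\,\sigma\p_\al\p_\bt\p^JV\quad(|K|\le l_*).
\end{equation}
Here $|J|\le n$, and $h_*$ has the form \eqref{vec} with some null tensors. In case (a), $V$ is the factor that receives fewer of the derivatives $\p^I$. By \eqref{C1},
\[
\|G\|_{L^\infty L^2}+\sum_{|K|\le l_*-1}\|\cL\p^KW_*\|_{L^\infty L^2}\ls\ep_1T^{-1/2}Y .
\]
Hence \eqref{C4} gives
\begin{equation}\label{vu}
\|\p^JV^v\,\p^2\p^KW_*^u\|_{L^2L^2}\ls\ep_1T^{-1/2}Y\qquad(|J|\le n+2,\ |K|\le l_*-1).
\end{equation}
We claim that, in the notation of Lemma \ref{energy},
\begin{equation}\label{RH}
\|\cR\|_{L^1L^1}+\|H\|_{L^1L^1}\ls\ep_1Y^2\qquad(1\le|I|\le l).
\end{equation}
Every term of $\cR$ and $H$ is trilinear, with one factor a derivative of $V$.

Suppose first that this factor comes from $V^u$. By Lemma \ref{nf} ii), the term is a combination of expressions $Q(\p^JV^u,\p^KW_*)\,\p\phi$ with $|J|\le n+1$ and $|K|\le l_*$. So \eqref{C2} applies.

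Suppose next that it comes from $V^v$. Since $\sigma$ is off-diagonal, one of the other two factors is either $\p\phi^u$, or $\p^2\p^KW_*^u$ with $|K|\le l_*-1$. In particular, in the second type of term in \eqref{Gterms}, $V^v$ occurs only in the component that multiplies $\p\phi^u$. As $|I|\ge1$, \eqref{vu} covers both possibilities.

In all cases the remaining factor has $L^2L^2$ norm $\ls T^{1/2}Y$, and \eqref{RH} follows.

\smallskip
\emph{The undifferentiated equation.} Here we use $\tilde W$. By \eqref{C1},
\begin{equation}\label{WW}
\|\cD(\tilde W-W)(t)\|_{H^m}\ls\ep_1T^{-1/2}e(t),\qquad\text{and so}\quad\cF(\tilde W-W)\ls\ep_1Y.
\end{equation}
By Lemmas \ref{transf} and \ref{nf} iii), the derivatives of $\cL\tilde W$ of order at most $m$ consist of two kinds of terms. The first are $Q_{\al\bt}(\p^JV,\p^KW_*)$ with $1\le|J|,|K|\le m+2$. The second are cubic, with two factors from $V$ and one from $W_*$, each carrying between $1$ and $m+4$ derivatives. Thus \eqref{C1}--\eqref{C3} give
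\begin{equation}\label{LW}
\|\cL\tilde W\|_{L^2H^m}\ls\ep_1T^{-1/2}Y .
\end{equation}

\smallskip
\emph{Conclusion.} Apply Lemma \ref{energy} to $\p^IW$ for $1\le|I|\le l$, and apply \eqref{Fest} with $h=0$ to $\tilde W$. In case (c) do the same for $U^R$. By \eqref{RH}--\eqref{LW} we obtain $Y^2\ls\sup_{I_T}e^2+\ep_1Y^2$, and therefore $Y\ls\sup_{I_T}e$.

Define the modified energy
\[
\hat E(t)=\tfrac12\|\cD\tilde W(t)\|_{L^2}^2+\sum_{1\le|I|\le l}\int\Theta^{00}[\p^IW]\,dx,
\]
adding in case (c) the modified energy of $U^R$. It is comparable to $e(t)^2$. By \eqref{RH} and \eqref{LW}, its variation on $I_T$ is $\ls\ep_1Y^2$. Hence
\[
\sup_{I_T}\hat E\le(1+C\ep_1)\hat E(T/2).
\]
Iterating down to a time in $[1,2]$ and using \eqref{init}, we conclude that
\begin{equation}\label{main}
X(U^R)+R^aX(U^{2R}-U^R)+R^{a-1}X(ZU^R)\ls\ep\,T^{C\ep_1}.
\end{equation}

\subsection{Improved estimates of the profiles}

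From \eqref{main}, and \eqref{WW} and \eqref{LW} in case (b),
\begin{equation}\label{I1}
\|f^{2R}-f^R\|_{L^\infty H^m}+T^{1/2}\|\p_t(f^{2R}-f^R)\|_{L^2H^m}\ls\ep R^{-a}T^{C\ep_1}.
\end{equation}
We next show that
\begin{equation}\label{I2}
\|x\tilde F^R\|_{L^\infty H^m}+T\|\tilde F^R\|_{L^2H^m}\ls\ep R^{1-a}T^{C\ep_1}.
\end{equation}
Consider the terms \eqref{terms} and their derivatives of order at most $m$. Multiplied by $t+|x|$, the quadratic terms have $L^2$ norm $\ls\ep R^{1-a}T^{-1/2+C\ep_1}$, by Lemma \ref{nf} i), \eqref{C1} and \eqref{main}. This suffices for both parts of \eqref{I2}.

For the cubic terms, \eqref{sob} and \eqref{main} give
\[
\jb x\,|\p^I\cD U^R|^2\ls\ep^2R^{1-a}T^{C\ep_1}\qquad(|I|\le m+3).
\]
Placing two factors in $L^\infty$ in this way gives the first part of \eqref{I2}. For the second part, note that
\[
\|\p^IF^R\|_{L^2L^2}\ls\ep\,T^{-1/2+C\ep_1}\qquad(|I|\le m+2).
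\]
Indeed, the terms containing $u$ are covered by Lemma \ref{nf} ii), \eqref{C2} and \eqref{main}, and $N_1(v,v)$ by the $L^4$ bound in \eqref{C1}. The remaining factor is $O(\ep_1T^{-1/2})$ in $L^\infty$. This proves \eqref{I2}.

Applying \eqref{boost} to $\tilde U^R$, and using \eqref{WW}, \eqref{main} and \eqref{I2}, we get
\begin{equation}\label{I3}
\|f^R\|_{L^\infty\cW^m}\ls\ep R^{1-a}T^{C\ep_1}.
\end{equation}
On $[0,2]$ the same bounds follow in the same way from \eqref{init}, with Sobolev embedding in place of Lemma \ref{coef}. This starts the bootstrap.

Take $\ep$ so small that $C\ep_1\le\eta$. Then \eqref{main}--\eqref{I3} give \eqref{B2}, \eqref{B3} and the first bound in \eqref{B1} with $C\ep$ in place of $\ep_1$. With these bounds, \eqref{dec} holds with $\ep$ in place of $\ep_1$. Then \eqref{rep} and \eqref{PJ} improve the second bound in \eqref{B1} in the same way. Choosing $C_1\ge2C$ proves Proposition \ref{boot}.

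By continuity, every $U^R$ is global and satisfies the above estimates for all $T\ge2$. We remove the mollification and let $R_*\to\infty$. By \eqref{main}, the $U^R$ converge in $\cX_n$ and are bounded in $\cX_N$, locally uniformly in time. The limit $U$ solves \eqref{sys}, with $\|U[t]\|_{\cX_N}\ls\ep\jb t^{C\ep}$ and $|\p u|\ls\ep\jb t^{-1/2}$. Uniqueness and continuity in $\cX_N$ follow from the local theory.

\section{Proof of the scattering result}\label{sS}

Now $C_1$ is fixed, so $\ep_1\ls\ep$. Let $f=\lim f^R$ be the profile of $\tilde U$, and let $f^\circ$ be that of $U$. Using \eqref{B2} and \eqref{B3} with $R=R(T)$, we have for $t,t'\in I_T$
\[
\|f(t)-f(t')\|_{L^2}\le2\|f-f^R\|_{L^\infty L^2}+T^{1/2}\|\p_tf^R\|_{L^2L^2}\ls\ep\,T^{\eta-a/2}\le\ep\,T^{-1/4}.
\]
By \eqref{WW}, the same bound holds for $f^\circ$. Interpolation with $\|f^\circ\|_{L^\infty H^N}\ls\ep\,T^{C\ep}$ gives
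\[
\|f^\circ(t)-f^\circ(t')\|_{H^{N-\delta}}\ls\ep\,T^{C\ep-\delta/(4N)}.
\]
For small $\ep$ this is summable over dyadic $T$. So $f^\circ(t)$ is $O(\ep)$ in $H^{N-\delta}$ and converges there to some $f^*$. This proves the uniform bound and the scattering in $\cX_{N-\delta}$, with $U^*=\mathrm{Im}\,\Lambda^{-1}e^{it\Lambda}f^*$.

It remains to estimate $v$ for $t\ge2$. Take $R$ comparable to $t$. By \eqref{main} and \eqref{C1},
\[
|v-v^R|+|v^R-\tilde v^R|\ls\ep\,t^{-a+C\ep}.
\]
By Sobolev embedding, \eqref{str} and \eqref{I3}, for any $2<p<\infty$,
\[
|\tilde v^R|\ls t^{-1+2/p}\|f^R(t)\|_{\cW^m}\ls\ep\,t^{-a+2/p+C\ep}.
\]
Choosing $p$ large and $\ep$ small completes the proof of Theorem \ref{thm1}. \qed

\section{Proof of the blow-up result}\label{sB}

We prove Theorem \ref{thm2}, and may assume $a\ge0$ and $N\ge1$. In this section
\[
s=x_1+t,\qquad q=x_1-t,\qquad y=x_2,\qquad\zeta=e^q,
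\]
so that $\Box=4\p_s\p_q+\p_y^2$. With \eqref{ex}, the unknowns $w_\pm=u\pm v$ satisfy
\begin{equation}\label{wpm}
(1\pm\p_qv)\Box w_\pm\pm\big(\p_qw_+\,\p_q\p_yw_\pm-\p_yw_+\,\p_q^2w_\pm\big)=\pm v .
\end{equation}
The pair $\bar U=(\bar u,0)$ with $\bar u=4ye^{-q}$ is an exact solution.

\subsection{Choice of the data}

Fix $\theta\in(\frac32+a,2)$ and $c>0$ with $(1+c)\theta<2$, and let $\kappa(y)=c(\jb y^\theta-1)$. We shall choose, in this order, $\zeta_0$ large, $d$ small and $R$ large. Put
\[
\mu=d^{N+1},\qquad\xi=s-\zeta-(\log\zeta_0-\zeta_0),\qquad\Psi=\xi+4\mu(\zeta-\zeta_0)+\kappa(y).
\]
Inside the set $\{t\ge0,\ \zeta\ge\zeta_0/2,\ |x|+2t\le R\}$, define the compact regions
\[
\mathcal O=\{\Psi\le14d\},\qquad\mathcal O_0=\{\xi+\kappa(y)\le0\}.
\]
The condition $t\ge0$ means $s\ge\log\zeta$. It follows that on both regions
\begin{equation}\label{reg}
\zeta\ge\zeta_0-1,\qquad c\jb y^\theta\le\zeta .
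\end{equation}

Let $\Xi\in C_c^\infty(\R^2)$ equal $1$ near the set of points with $t=0$ and $|x|\le R$ that satisfy \eqref{reg}. We take it supported in $\{e^{x_1}\ge\zeta_0/2,\ c\jb y^\theta\le2e^{x_1}\}$, as a product of fixed cutoffs in $x_1-\log\zeta_0$, $c\jb y^\theta e^{-x_1}$ and $|x|/R$. Its derivatives are then bounded independently of $\zeta_0$ and $R$. Let $\chi\in C_c^\infty((0,2))$ satisfy $0\le\chi\le1=\chi(1)$. With $\xi$ evaluated at $t=0$, set
\[
u_0=4ye^{-x_1}\Xi,\quad u_1=\big(4ye^{-x_1}+\mu\chi(\xi/d)\big)\Xi,\quad v_0=0,\quad v_1=-\mu\chi(\xi/d)\,\Xi .
\]
Uniformly in $R$,
\[
\|\jb x^a{\bf d}\|_{H^N}^2\ls\int_{\log(\zeta_0/2)}^\infty e^{-2x_1}e^{(3+2a)x_1/\theta}\,dx_1+C(\zeta_0)d^2 .
\]
Since $(3+2a)/\theta<2$, the norm is at most $\ep$ for $\zeta_0$ large and $d$ small.

Suppose that a $C^3$ solution $U$ exists for $0\le t\le R$. Put $\rho_\pm=\p_q(w_\pm-\bar u)$, so that $\p_qv=\frac12(\rho_+-\rho_-)$. On $\mathcal O\cap\{t=0\}$ we have
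\begin{equation}\label{rho0}
v=\rho_+=0,\qquad\rho_-=-\mu\chi(\xi/d).
\end{equation}

\subsection{Domains of dependence}

Consider a point of $\mathcal O$ at which
\begin{equation}\label{hyp}
\p_yw_+=4/\zeta,\qquad|\rho_\pm|\le2\mu,\qquad|\rho_+\kappa'|\le2\mu .
\end{equation}
By \eqref{reg}, the principal symbols of both equations \eqref{wpm} are close there to that of $\Box$. In particular, the cone $|x|+2t=R$ is spacelike at such points.

Let $\lambda=1-4\mu$ and $r=y\kappa'/\zeta$. Then $0\le r\le\theta$ and $\kappa'^2/(4\lambda\zeta)\le cr$. The values of the symbols on $d\Psi=ds-\lambda\zeta\,dq+\kappa'dy$, divided by $4\lambda\zeta$, are
\begin{equation}\label{space}
-(1\pm\p_qv)\Big(1-\frac{\kappa'^2}{4\lambda\zeta}\Big)\pm\Big(r-\lambda-\frac{\rho_+\kappa'}4\Big)\le-1+3\mu+cr+|r-\lambda|<0 .
\end{equation}
Indeed, the middle expression is at most $-\mu$ when $r\le\lambda$, and at most $-2+7\mu+(1+c)\theta$ when $r>\lambda$. Also $\p_t\Psi>0$. So the surface $\Psi=14d$ is a spacelike future boundary for both equations wherever \eqref{hyp} holds.

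The same computation with $\mu=0$ shows that the future boundary of $\mathcal O_0$ is spacelike or null for the symbols of $\bar U$. The difference $U-\bar U$ solves a linear homogeneous system with those principal symbols, and its data vanish on $\mathcal O_0$. The energy inequality gives
\begin{equation}\label{front}
U=\bar U\quad\text{on }\mathcal O_0 .
\end{equation}

Finally let $e_\pm=\p_yw_\pm-4e^{-q}$, whose data vanish on $\mathcal O$. When \eqref{wpm} is differentiated in $y$, the terms not involving $e=(e_+,e_-)$ cancel, because $(\p_qe^{-q})^2=e^{-q}\p_q^2e^{-q}$. We are left with
\begin{equation}\label{epm}
(1\pm\p_qv)\Box e_\pm\pm\big(\p_qw_+\,\p_q\p_ye_\pm-\p_yw_+\,\p_q^2e_\pm\big)=O(|e|+|\p e|).
\end{equation}

\subsection{Reduction to one dimension and crossing of characteristics}

We claim that
\begin{equation}\label{claim}
e_\pm=0,\qquad|\rho_\pm|\le\tfrac32\mu\qquad\text{on }\mathcal O .
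\end{equation}
This holds at $t=0$. Suppose it holds for $t\le t_1$. The sections of $\mathcal O$ in $y$ are intervals containing $0$, so $v$ and $\rho_\pm$ are independent of $y$ for $t\le t_1$. By \eqref{front}, they vanish where $\xi\le0$. In the part of $\mathcal O$ where $\xi\ge0$ we have
\begin{equation}\label{strip}
\xi+\kappa(y)\le15d,\qquad\zeta\le\zeta_0+4d/\mu,
\end{equation}
and in particular $|\kappa'|\le1$. Thus \eqref{hyp} holds for $t\le t_1$.

By compactness, the future boundary of $\mathcal O$ remains spacelike, and $|\rho_\pm|\le2\mu$, up to a slightly later time $t_2$. The energy inequality for \eqref{epm} gives $e_\pm=0$ up to $t_2$. On $y=0$, in the coordinates $(s,\zeta)$, the system \eqref{wpm} therefore becomes
\begin{equation}\label{1d}
\zeta\p_\zeta v=\p_qv=\frac{\rho_+-\rho_-}2,\qquad
(1\pm\p_qv)\p_s\rho_\pm\mp\p_\zeta\rho_\pm=\pm\Big(\frac v4+\frac{\rho_+}\zeta\Big).
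\end{equation}
The characteristics of $v$, $\rho_+$ and $\rho_-$ have $ds/d\zeta=0$, $-(1+\p_qv)$ and $1-\p_qv$ respectively. Followed backward in time they stay in $\mathcal O$, since $\Psi$ and $|x|+2t$ decrease along them.

Backward along the first two families, $\zeta$ increases and $d\xi/d\zeta\le-1$. By \eqref{strip}, they reach $\xi=0$ or $t=0$ within a $\zeta$-interval of length $15d$, and there $v=\rho_+=0$. Integrating \eqref{1d} gives
\[
|v|+|\rho_+|\ls d\mu/\zeta .
\]
Along the third family, the source vanishes where $\xi\le0$. Using \eqref{strip} again, we find that $\rho_-$ differs from its initial value by $O(d\mu\log(1/\mu))$. As $\mu=d^{N+1}$, for $d$ small we obtain
\begin{equation}\label{close}
|\rho_+|+\big|\rho_--\rho_-|_{t=0}\big|\le\mu/3
\end{equation}
along every characteristic of the third family. With \eqref{rho0}, this gives \eqref{claim} up to $t_2$. By continuity, \eqref{claim} and \eqref{close} hold throughout $\mathcal O$.

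Now follow forward in time the characteristic of the third family that starts at $t=0$, $y=0$, $\xi=d$. Initially $\rho_-=-\mu$ and $\zeta<\zeta_0$. As long as the curve stays in $\mathcal O$, \eqref{close} gives
\[
\rho_-\le-\tfrac23\mu,\qquad\frac{d\xi}{d\zeta}=-\p_qv\le-\frac\mu3 .
\]
Hence, while $\xi\ge0$, we have $\zeta\le\zeta_0+3d/\mu$ and $\Psi\le13d$. We also have $|x|+2t<R$, provided $R$ was chosen large in terms of $\zeta_0$ and $d$. The curve therefore reaches $\xi=0$ without leaving $\mathcal O$. At that point $\rho_-=0$ by \eqref{front}, which is a contradiction. Theorem \ref{thm2} is proved. \qed

\end{document}
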